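\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\BG}{{\mathbb G}}
\newcommand{\BN}{{\mathbb N}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Specialization of formal groups of arbitrary height]{Grothendieck's specialization conjecture\\ for formal groups of arbitrary height}
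\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any commutative formal Lie group over an algebraically closed field of characteristic $p$, we determine the isogeny classes to which it can be deformed. In finite height this is Grothendieck's conjecture, proved by Oort; the general case answers a question of Y.~Yang. As a consequence, we classify the isogeny-invariant closed subsets of the scheme of $d$-dimensional formal group laws. We also solve the similar problem for affine commutative algebraic groups, and we show that every smooth connected commutative algebraic group is a degeneration of an abelian variety.
\end{abstract}

\keywords{Formal group, Cartier module, Newton polygon, Witt vectors, unipotent group}
\subjclass[2020]{14L05, 14L15, 14D15}

\maketitle
\tableofcontents

\section{Introduction}
In what follows, $p$ is a prime and $k$ is an algebraically closed field of characteristic $p$.

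\subsection{Conventions}
The letter $K$ stands for an arbitrary algebraically closed extension of $k$.

A \emph{formal group} over a ring $R$ is a commutative formal Lie group that can be given by a formal group law in finitely many variables. Base change is performed on the coefficients of the law; this is also how the generic fiber is understood if $R$ is a domain. No assumption is made on the height.

An \emph{algebraic group} over $K$ is a smooth connected commutative group scheme of finite type. We write $W_r$ for the algebraic group of Witt vectors of length $r$ and $\hat W_r$ for its formal completion. For a partition $\lambda=(\lambda_1\ge\lambda_2\ge\ldots)$ we put
\[
|\lambda|:=\sum_i\lambda_i,\qquad W_\lambda:=\prod_i W_{\lambda_i},\qquad \hat W_\lambda:=\prod_i \hat W_{\lambda_i}.
\]

\subsection{The problem}
\subsubsection{Isogeny types}
For coprime integers $1\le e\le h$, let $L_{e,h}$ be the standard simple $p$-divisible formal group of dimension $e$ and height $h$. By the classification of Dieudonn\'e and Manin (see \cite[Ch.~II]{Man} or \cite[Ch.~V]{Zi}), for every formal group $G$ over $K$ there is an isogeny
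\begin{equation}\label{e:classification}
\hat W_\lambda\times\prod_{(e,h)\in\nu}L_{e,h}\to G,
\end{equation}
where the partition $\lambda$ and the finite multiset $\nu$ are uniquely determined by $G$. We call $(\nu,\lambda)$ the \emph{type} of $G$ and write $\tau(G)=(\nu(G),\lambda(G))$. The type of a formal group over an arbitrary field is defined by passing to the algebraic closure.

The \emph{dimension} and the \emph{height} of $\nu$ are the sums of the numbers $e$ and $h$, respectively. Thus $\dim G=\dim\nu+|\lambda|$. The group $G$ has finite height (i.e., it is $p$-divisible) if and only if $\lambda=\emptyset$.

\subsubsection{The order on types}
Let $Q_\nu:[0,\infty)\to\BR$ be the continuous concave piecewise linear function with $Q_\nu(0)=0$ which has a segment of slope $e/h$ and horizontal length $h$ for each $(e,h)\in\nu$ and is constant afterwards. For $m\ge 1$ let
\[
r_m(\lambda):=\sum_i\min(m,\lambda_i).
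\]
This is the number of boxes in the first $m$ columns of the Young diagram of $\lambda$. The kernel of $p^m:G\to G$ has dimension $r_m(\lambda(G))$, see \cite[\S 3]{Ya}.

For types of the same dimension, we write $(\nu,\lambda)\le(\nu_0,\mu)$ if
\begin{equation}\label{e:order}
Q_\nu\ge Q_{\nu_0}\quad\mbox{ and }\quad r_m(\lambda)\le r_m(\mu)\mbox{ for all }m\ge1.
\end{equation}
This is a partial order.

\subsubsection{The specialization theorem}\label{sss:Yang}
Y.~Yang \cite[Thm.~A]{Ya} proved the following: \emph{if $G$ is a formal group over a local domain of characteristic $p$, then the type of its generic fiber is less than or equal to the type of its closed fiber.}\footnote{The domain need not be noetherian. The ``extended Newton polygon'' of \cite{Ya} is the function $y\mapsto y-Q_\nu(y)$.} For $p$-divisible groups this is Grothendieck's theorem.

\subsubsection{The converse}
Question~1.1 of \cite{Ya} asks whether every inequality $\tau\le\tau_0$ is realized by \emph{some} formal group over $k[[t]]$. For $p$-divisible groups, Grothendieck's conjecture \cite{Gr} is more demanding: the closed fiber is prescribed up to isomorphism rather than up to isogeny. We answer Yang's question in this stronger form.

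\subsection{Results on formal groups}
\begin{thm}\label{t:main}
Let $G_0$ be a formal group over $k$, and let $\tau$ be a type such that $\tau\le\tau(G_0)$. Then there exists a formal group over $k[[t]]$ whose closed fiber is isomorphic to $G_0$ and whose generic fiber has type $\tau$.
\end{thm}

\subsubsection{The scheme of formal group laws}
Let $\cF_d$ be the affine $k$-scheme of commutative formal group laws of dimension $d$. For a type $\tau$ of dimension $d$, let $S_\tau\subset\cF_d$ be the set of all points (not necessarily closed) of type $\tau$, and let
\[
Z_\tau:=\bigcup_{\tau'\ge\tau}S_{\tau'}.
\]
A subset of $\cF_d$ is said to be \emph{isogeny-invariant} if it is a union of some of the sets $S_\tau$.

\begin{thm}\label{t:irreducible}
There is a point $\eta_\tau\in S_\tau$ whose closure equals $Z_\tau$. In particular, $S_\tau$ is irreducible, and its closure is $Z_\tau$.
\end{thm}

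\begin{cor}\label{c:invariant}
(i) The irreducible closed isogeny-invariant subsets of $\cF_d$ are exactly the sets $Z_\tau$.

(ii) An isogeny-invariant subset is closed if and only if the corresponding set of types is upward closed. In this case it is a finite union of sets $Z_\tau$.
\end{cor}

If $d=1$ then the types are the heights $1<2<\ldots<\infty$, and Corollary~\ref{c:invariant}(i) becomes the characteristic $p$ part of the invariant prime ideal theorem of Landweber and Morava \cite{La}.

\subsection{Results on algebraic groups}
An affine algebraic group over $K$ is the product of a torus and a unipotent group, and the latter is isogenous to $W_\mu$ for a unique partition $\mu$, see \cite[Ch.~VII]{Se}.

\begin{thm}\label{t:affine}
Let $G_0$ be an affine algebraic group over $k$ of dimension $d$ whose unipotent part is isogenous to $W_\mu$. The following properties of a partition $\lambda$ with $|\lambda|\le d$ are equivalent:

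(i) $r_m(\lambda)\le r_m(\mu)$ for all $m\ge1$;

(ii) there exists a smooth affine commutative group scheme over $k[[t]]$ with closed fiber $G_0$ whose geometric generic fiber is an algebraic group isogenous to $\BG_m^{d-|\lambda|}\times W_\lambda$.
\end{thm}

In the next theorem the base may have mixed characteristic. By a \emph{finite extension} of a complete discrete valuation ring we mean its integral closure in a finite extension of its field of fractions.

\begin{thm}\label{t:abelian}
Let $G_0$ be any algebraic group over $k$, and let $B$ be its maximal abelian quotient. Let $R_0$ be a complete discrete valuation ring with residue field $k$. Then over some finite extension of $R_0$ there exist smooth separated commutative group schemes $\cG$ and $\cG'$ of finite type, both with closed fiber $G_0$, such that

(i) the generic fiber of $\cG$ is an extension of an abelian variety of dimension $\dim B$ by a split torus;

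(ii) the generic fiber of $\cG'$ is an abelian variety.
\end{thm}

In particular, \emph{every unipotent algebraic group over $k$ is the reduction of a torus}, and the torus can be taken in characteristic $0$.

\subsection{Sketch of the proof of Theorem~\ref{t:main}}
A formal group is given by the structure constants of its Cartier module, and these can be chosen freely. There are infinitely many of them, and the closure of a subset of an infinite-dimensional affine space need not be detected by arcs. So one cannot simply compose several deformations.

We separate the problem into two parts. Let $\tau=(\nu,\lambda)$. The second condition in \eqref{e:order} is the Gale--Ryser criterion for the existence of a certain matrix of zeros and ones. Such a matrix allows us to bring the structure constants of $G_0$ to a block triangular form that depends only on $\lambda$. The first $|\lambda|$ rows then range over a \emph{linear} space, which also contains the constants of $\hat W_\lambda$; here we move along a straight line. The remaining diagonal block has to be deformed to a group of finite height. The type of such a group is seen on a finite truncation of the constants, so this part of the problem is finite-dimensional, and it reduces to Oort's theorem.

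\subsection{Relation to earlier work}
(i) Grothendieck's conjecture for $p$-divisible groups was proved by F.~Oort \cite{O1,O2}, using \cite{dJO}. It gives the case of Theorem~\ref{t:main} in which $G_0$ has finite height. We use this theorem and do not reprove it. Similarly, the irreducibility of $S_\tau$ for $\tau$ of finite height comes from E.~Viehmann's work \cite{Vi} on Rapoport--Zink spaces.

(ii) In infinite height, Yang \cite[Thm.~C]{Ya} constructed deformations of $\hat W_{r+1}$ to $\hat\BG_m\times\hat W_r$ and of $\hat W_{a-1}\times\hat W_{b+1}$ to $\hat W_a\times\hat W_b$, where $a\ge b+2$. Our proofs use the specialization theorem from \cite{Ya}, but not these families.

(iii) The arguments of \S\ref{s:triangular} and \S\ref{s:unipotent} imitate the classical description of closures of conjugacy classes of nilpotent matrices in terms of dominance of partitions and partial flags, see \cite{Ge,KP}.

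(iv) Deformations of $\BG_a$ to $\BG_m$ are studied in \cite{WW}. Deformations of $W_n$ to a torus are due to T.~Sekiguchi and N.~Suwa, see \cite{Sek} and the account of their theory in \cite{MRT}. The idea of building such a deformation one dimension at a time from Artin--Hasse characters defined modulo a power of the uniformizer is theirs. What we add in \S\ref{s:dilatation} is that \emph{every} algebraic group can be obtained as the closed fiber. Part (ii) of Theorem~\ref{t:abelian} then follows from Mumford's construction \cite{Mu,FC}. For a non-affine $G_0$ we do not determine all possible generic fibers.

\subsection{Organization}
In \S\ref{s:constants} we recall the language of structure constants, and in \S\ref{s:triangular} we establish the triangular form.

Theorem~\ref{t:main} is proved in \S\ref{s:main}. Theorem~\ref{t:irreducible} and Corollary~\ref{c:invariant} are proved in \S\ref{s:strata}.

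The remaining sections are about algebraic groups. In \S\ref{s:unipotent} we deform unipotent groups to unipotent ones. In \S\ref{s:dilatation} we prove Theorems~\ref{t:affine} and~\ref{t:abelian}.

Appendix~\ref{s:arcs} contains a standard lemma on arcs.

\section{Structure constants}\label{s:constants}
This section collects the facts from Cartier theory that we need.

\subsection{The scheme $\cM_d$}
\subsubsection{Cartier modules}
Let $R$ be a $k$-algebra, and let $\BE_R$ be its $p$-typical Cartier ring. In $\BE_R$ one has
\begin{equation}\label{e:relations}
FV=VF=p,\qquad F[a]=[a^p]F,\qquad [a]V=V[a^p]\quad (a\in R),
\end{equation}
and $V^n\BE_R$ is a two-sided ideal.

Let $M$ be the Cartier module of a formal group $G$ over $R$. Then $V:M\to M$ is injective, $M$ is $V$-adically complete, and $M/VM=\Lie G$. A \emph{$V$-basis} is a family $e_1,\ldots,e_d\in M$ lifting a basis of $\Lie G$. Every element of $M$ has a unique expansion $\sum_{n,j}V^n[a_{n,j}]e_j$. In particular,
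\begin{equation}\label{e:constants}
Fe_i=\sum_{n\ge0}\sum_{j=1}^dV^n[c_{n,i,j}]e_j,\qquad c_{n,i,j}\in R.
\end{equation}

\subsubsection{Definition of $\cM_d$}
Let $\cM_d$ be the spectrum of the polynomial $k$-algebra in the variables $c_{n,i,j}$, where $n\ge0$ and $1\le i,j\le d$. For $c\in\cM_d(R)$, let $M(c)$ be the $\BE_R$-module with generators $e_1,\ldots,e_d$ and relations \eqref{e:constants}. By Cartier's theorem (see \cite[4.23, 4.39, 4.43]{Zi}), $M(c)$ is the Cartier module of a formal group $G_c$, the $e_i$ form a $V$-basis, and the formation of $G_c$ commutes with base change. We write $\tau(c)$ for $\tau(G_c)$ if $R$ is a field. Thus every point of $\cM_d$ has a type.

\subsubsection{Remark}\label{sss:lifting}
Let $R$ be a local $k$-algebra with residue field $K$, and let $G$ be a formal group over $R$. Every $V$-basis for the closed fiber lifts to a $V$-basis for $G$: it suffices to lift the coefficients of the above expansions. So every deformation of $G_c$, $c\in\cM_d(K)$, comes from a lift of $c$ to $\cM_d(R)$.

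\subsection{Extensions}
\subsubsection{Block triangular constants}\label{sss:blocks}
Let $d=d'+d''$. Suppose that $c\in\cM_d(K)$ satisfies $c_{n,i,j}=0$ whenever $i\le d'<j$. Let $c'\in\cM_{d'}(K)$ and $c''\in\cM_{d''}(K)$ be the diagonal blocks. The relations \eqref{e:constants} give a complex
\[
0\to M(c')\to M(c)\to M(c'')\to0.
\]
It is exact modulo $V$, so it is exact. Thus $G_c$ is an extension of $G_{c''}$ by $G_{c'}$.

Conversely, every extension of formal groups over $K$ has this form: choose a $V$-basis for the subgroup and complete it.

\begin{lem}\label{l:extension}
Let $0\to G'\to G\to G''\to0$ be an exact sequence of formal groups over $K$.

(i) The multiset $\nu(G)$ is the sum of $\nu(G')$ and $\nu(G'')$.

(ii) If $G''$ has finite height then $\lambda(G)=\lambda(G')$.
\end{lem}

\begin{proof}
Formal groups over $K$ up to isogeny form an abelian category of finite length whose simple objects are $\hat\BG_a$ and the groups $L_{e,h}$, see \cite[Ch.~II]{Man}. All composition factors of $\hat W_r$ equal $\hat\BG_a$. So (i) is the Jordan--H\"older theorem.

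In the situation of (ii), the kernel of $p^m$ on $G''$ is finite. So the kernels of $p^m$ on $G$ and $G'$ have the same dimension for every $m$.
\end{proof}

\subsection{Truncation}
\begin{lem}\label{l:truncation}
For every $h\ge1$ there exists $N$ with the following property. Suppose that $c,\tilde c\in\cM_d(K)$, that $c_{n,i,j}=\tilde c_{n,i,j}$ for all $n<N$, and that $G_c$ has finite height $h$. Then $G_{\tilde c}\simeq G_c$.
\end{lem}

\begin{proof}
There is a number $m\ge1$, depending only on $h$, such that a $p$-divisible group of height $h$ over $K$ is determined up to isomorphism by its kernel of $p^m$. This goes back to \cite{Man}; see \cite{LNV} for the optimal bound. Put $N:=mh+1$.

Let $M:=M(c)$ and $\tilde M:=M(\tilde c)$. Their defining relations agree modulo $V^N\BE_K$, so
\begin{equation}\label{e:truncation}
M/V^NM\simeq\tilde M/V^N\tilde M.
\end{equation}
The module $M$ is the covariant Dieudonn\'e module of $G_c$. Since $M/pM$ has length $h$ and $V$ is nilpotent on it, we have $V^hM\subset pM$. So $V^{N-1}M\subset p^mM$. By \eqref{e:truncation},
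\[
V^{N-1}\tilde M\subset p^m\tilde M+V^N\tilde M.
\]
Given $x_0\in\tilde M$, choose inductively $y_i$ and $x_{i+1}$ so that $V^{N-1}x_i=p^my_i+V^Nx_{i+1}$. Then $V^{N-1}x_0=p^m\sum_iV^iy_i$. Thus $V^{N-1}\tilde M\subset p^m\tilde M$.

Therefore $G_{\tilde c}$ has finite height, and \eqref{e:truncation} induces an isomorphism $M/p^mM\simeq\tilde M/p^m\tilde M$. By the choice of $m$, we get $G_{\tilde c}\simeq G_c$.
\end{proof}

\section{The triangular form}\label{s:triangular}
In this section we describe all formal groups of type $\ge(\nu,\lambda)$ in terms of those of type $\ge(\nu,\emptyset)$. We fix a type $\tau=(\nu,\lambda)$ of dimension $d$ and put $d':=|\lambda|$, $d'':=\dim\nu$. Let $a_1\ge\ldots\ge a_s$ be the lengths of the columns of $\lambda$, so that
\begin{equation}\label{e:columns}
r_m(\lambda)=a_1+\ldots+a_{\min(m,s)}.
\end{equation}

\subsection{A filtration}
\subsubsection{The Gale--Ryser theorem}\label{sss:Gale}
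Let $\mu$ be a partition such that $r_m(\lambda)\le r_m(\mu)$ for all $m$. By \cite{Ga,Ry}, there is a matrix $(\epsilon_{ij})$ of zeros and ones such that
\begin{equation}\label{e:Gale}
\sum_i\epsilon_{ij}=a_j\ \mbox{ for }1\le j\le s,\qquad \sum_{j=1}^s\epsilon_{ij}\le\mu_i\ \mbox{ for all }i.
\end{equation}
The theorem is often stated only for $|\lambda|=|\mu|$. The general case reduces to this one by appending to $\lambda$ some columns of length $1$. This preserves the inequalities because the sequence $r_m(\mu)$ increases strictly until it reaches $|\mu|$.

\begin{lem}\label{l:filtration}
Let $G$ be a formal group over $K$ such that $r_m(\lambda)\le r_m(\lambda(G))$ for all $m$. Then there are formal subgroups
\[
0=G^0\subset G^1\subset\ldots\subset G^s\subset G
\]
such that $G^j/G^{j-1}$ has dimension $a_j$ and is killed by $p$.
\end{lem}

\begin{proof}
Let $\mu:=\lambda(G)$, and choose $(\epsilon_{ij})$ as in \eqref{e:Gale}. For $l\le r$, regard $\hat W_l$ as a subgroup of $\hat W_r$ via the iterated Verschiebung of Witt vectors. Put
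\[
H^j:=\prod_i\hat W_{\epsilon_{i1}+\ldots+\epsilon_{ij}}\subset\hat W_\mu.
\]
Then $H^j/H^{j-1}\simeq\hat\BG_a^{a_j}$. Let $G^j$ be the image of $H^j$ under an isogeny \eqref{e:classification}. It is a formal Lie subgroup of the same dimension as $H^j$, and $G^j/G^{j-1}$ is a quotient of $H^j/H^{j-1}$.
\end{proof}

\subsection{$\lambda$-triangular constants}
\subsubsection{Definition}\label{sss:triangular}
Divide $\{1,\ldots,d\}$ into consecutive intervals $I_1,\ldots,I_s,I''$ of lengths $a_1,\ldots,a_s,d''$. We say that $c\in\cM_d(R)$ is \emph{$\lambda$-triangular} if for each $l\in\{1,\ldots,s\}$ one has
\[
c_{n,i,j}=0\quad\mbox{ whenever }\quad i\in I_l,\ \ j\notin I_1\cup\ldots\cup I_{l-1}.
\]
We write such a point as $c=(b,c'')$. Here $c''\in\cM_{d''}(R)$ is the diagonal block corresponding to $I''$, and $b$ is the collection of all other constants that are not required to vanish. The collections $b$ form an affine space $\cN$, usually of infinite dimension. The diagonal block $c'\in\cM_{d'}(R)$ is a part of $b$.

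\begin{prop}\label{p:triangular}
(i) If $c=(b,c'')\in\cM_d(K)$ is $\lambda$-triangular and $\tau(c'')\ge(\nu,\emptyset)$, then $\tau(c)\ge\tau$.

(ii) Every formal group over $K$ of type $\ge\tau$ is isomorphic to $G_c$ for some $c$ as in (i).

(iii) There exists $b^*\in\cN(k)$ such that the corresponding block $c'$ satisfies $G_{c'}\simeq\hat W_\lambda$.
\end{prop}

\begin{proof}
Let $c$ be $\lambda$-triangular. By \S\ref{sss:blocks}, $G_c$ has subgroups $0=G^0\subset\ldots\subset G^s$ such that $G^j/G^{j-1}$ has dimension $a_j$ and zero structure constants, and $G_c/G^s=G_{c''}$. Thus $G^j/G^{j-1}\simeq\hat\BG_a^{a_j}$. By Lemma~\ref{l:extension}(i),
\begin{equation}\label{e:same nu}
\nu(G_c)=\nu(G_{c''}).
\end{equation}

(i) The first condition in \eqref{e:order} follows from \eqref{e:same nu}. The second one follows from \eqref{e:columns} because $G^{\min(m,s)}$ is killed by $p^m$.

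(ii) Let $\tau(G)\ge\tau$. Choose a filtration as in Lemma~\ref{l:filtration} and a $V$-basis adapted to it. On the Cartier module of $G^j/G^{j-1}$ we have $VF=p=0$. Since $V$ is injective, $F=0$ there. So the structure constants $c$ are $\lambda$-triangular. By \eqref{e:same nu}, $\tau(c'')\ge(\nu,\emptyset)$.

(iii) The Cartier module of $\hat W_r$ has a $V$-basis $f_1,\ldots,f_r$ with $Ff_1=0$ and $Ff_j=f_{j-1}$ for $j>1$, see \cite[4.40]{Zi}. Exactly $a_j$ of the factors of $\hat W_\lambda$ have a basis vector $f_j$. Number these vectors by the elements of $I_j$.
\end{proof}

\section{Deformations with prescribed generic type}\label{s:main}
Here we prove Theorem~\ref{t:main}. We first treat the case where $\tau$ has finite height and $G_0$ is arbitrary.

\subsection{Oort's theorem}
\subsubsection{The statement}
Let $X$ be a $p$-divisible group over $K$. Let $\gamma$ be a Newton polygon of a $p$-divisible group of the same height and dimension, lying on or below that of $X$ (here polygons are drawn convex). Oort's theorem \cite{O1}, \cite[Thm.~2.1]{O2} says that $X$ has a deformation with generic Newton polygon $\gamma$ over a complete noetherian local $K$-algebra $R$ which is a domain with residue field $K$.

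We will use it in the following form.

\begin{lem}\label{l:Oort}
Suppose that $(\nu,\emptyset)\le(\nu',\emptyset)$. Then every point of $\cM_d$ of type $(\nu',\emptyset)$ is a specialization of a point of type $(\nu,\emptyset)$.
\end{lem}

\begin{proof}
Let $h$ and $h'$ be the heights of $\nu$ and $\nu'$. Since $Q_\nu(h')\ge Q_{\nu'}(h')=d$, we have $h\le h'$. The geometric fiber at the given point is a connected $p$-divisible group $X$ of height $h'$. Let $\gamma$ be the Newton polygon of the product of a group of type $(\nu,\emptyset)$ and an \'etale group of height $h'-h$. The inequality $Q_\nu\ge Q_{\nu'}$ on $[0,h']$ says that $\gamma$ lies on or below the polygon of $X$.

Let $X_R$ be the deformation provided by Oort's theorem. By \cite[\S 2.2]{Ta}, it corresponds to a formal group over $R$. The generic fiber of this formal group is the formal completion of the generic fiber of $X_R$, so it has type $(\nu,\emptyset)$. It remains to use \S\ref{sss:lifting}.
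\end{proof}

\subsection{The case where the generic fiber has finite height}
\begin{prop}\label{p:finite height}
Let $x\in\cM_d(k)$ and $(\nu,\emptyset)\le\tau(x)$. Then $x$ lifts to a point of $\cM_d(k[[t]])$ whose generic type is $(\nu,\emptyset)$.
\end{prop}

\begin{proof}
Let $\tau(x)=(\nu_0,\mu)$. Let $d_0$ and $h_0$ be the dimension and the height of $\nu_0$, and let $u:=|\mu|=d-d_0$.

\smallskip
\emph{Step 1: passing to a large finite height.} Choose an integer $q\ge1$ such that $1/q\le e/h$ for all pairs $(e,h)$ occurring in $\nu$ or $\nu_0$. Let $\nu'$ be obtained from $\nu_0$ by adding $u$ copies of $(1,q)$. We claim that
\begin{equation}\label{e:intermediate}
(\nu,\emptyset)\le(\nu',\emptyset).
\end{equation}
Indeed, on $[0,h_0]$ we have $Q_{\nu'}=Q_{\nu_0}\le Q_\nu$. For $y\ge h_0$ we have
\[
Q_{\nu'}(y)=\min\bigl(d,\;d_0+(y-h_0)/q\bigr).
\]
This is at most $Q_\nu(y)$ because $Q_\nu(h_0)\ge d_0$ and the slope of $Q_\nu$ is at least $1/q$ until $Q_\nu$ reaches the value $d$.

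Apply Proposition~\ref{p:triangular}(ii) to the type $(\nu_0,\mu)$ itself. We get $G_x\simeq G_c$, where $c$ is $\mu$-triangular. By \eqref{e:same nu}, $\tau(c'')=(\nu_0,\emptyset)$. Note that $c_{n,i,j}=0$ if $i\le u$ and $j\ge i$. Deform $c$ by replacing the zeros $c_{q-1,i,i}$, $1\le i\le u$, with $t$. By \S\ref{sss:blocks}, the geometric generic fiber of this deformation has a filtration whose successive quotients are $G_{c''}$ and $u$ copies of the one-dimensional group given by $Fe=V^{q-1}[t]e$. The latter group has height $q$. By Lemma~\ref{l:extension}(i), the generic fiber has type $(\nu',\emptyset)$.

\smallskip
\emph{Step 2: a generization of the required type.} By Step 1 and \S\ref{sss:lifting}, $x$ is a specialization of a point of type $(\nu',\emptyset)$. By \eqref{e:intermediate} and Lemma~\ref{l:Oort}, it is therefore a specialization of a point $y\in\cM_d$ of type $(\nu,\emptyset)$.

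\smallskip
\emph{Step 3: finding an arc.} Let $N$ be the number given by Lemma~\ref{l:truncation} for the height of $\nu$. Let $\rho:\cM_d\to\BA^{Nd^2}$ be the projection to the coordinates $c_{n,i,j}$ with $n<N$. The closure of $\rho(y)$ is an irreducible variety containing $\rho(x)$. By Lemma~\ref{l:arc}, there is a morphism $\Spec k[[t]]\to\BA^{Nd^2}$ that takes the closed point to $\rho(x)$ and the generic point to $\rho(y)$. Lift it to a point $x(t)\in\cM_d(k[[t]])$ by keeping the coordinates with $n\ge N$ equal to those of $x$. Then $x(0)=x$.

Embed $k((t))$ and the residue field of $y$ into one algebraically closed field $K$, compatibly on the residue field of $\rho(y)$. Then $x(t)$ and $y$ give two points of $\cM_d(K)$ with the same image under $\rho$. By Lemma~\ref{l:truncation}, they have the same type.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Let $\tau=(\nu,\lambda)$, and use the notation of \S\ref{s:triangular}. By Proposition~\ref{p:triangular}(ii), $G_0$ is given by $\lambda$-triangular constants $(b_0,c''_0)$ with $\tau(c''_0)\ge(\nu,\emptyset)$. By Proposition~\ref{p:finite height}, $c''_0$ lifts to a point $c''(t)\in\cM_{d''}(k[[t]])$ of generic type $(\nu,\emptyset)$; if $d''=0$, there is nothing to lift. Put
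\[
b(t):=(1-t)b_0+tb^*\in\cN(k[t]),
\]
where $b^*$ is as in Proposition~\ref{p:triangular}(iii). The constants $(b(t),c''(t))$ define a formal group $G$ over $k[[t]]$ with closed fiber $G_0$.

Let $c'(t)\in\cM_{d'}(k[t])$ be the block contained in $b(t)$, and let $\tau'$ be its type over $k(t)$. Proposition~\ref{p:triangular}(i), applied to the type $(\emptyset,\lambda)$, shows that $\tau'\ge(\emptyset,\lambda)$. On the other hand, the fiber at $t=1$ is $\hat W_\lambda$, so $\tau'\le(\emptyset,\lambda)$ by \S\ref{sss:Yang}.

Thus the geometric generic fiber of $G$ is an extension of a group of type $(\nu,\emptyset)$ by a group of type $(\emptyset,\lambda)$. By Lemma~\ref{l:extension}, it has type $(\nu,\lambda)$. \qed

\section{The isogeny strata of $\cF_d$}\label{s:strata}
\subsection{Catalogues}
\subsubsection{Definition}
We borrow the word ``catalogue'' from \cite{dJO}. By a \emph{catalogue for $\tau$} we mean an integral $k$-scheme $Y$ with a commutative formal Lie group (given Zariski-locally on $Y$ by a formal group law) such that

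(a) all its fibers have type $\ge\tau$;

(b) for each $K$, every formal group over $K$ of type $\tau$ is isomorphic to the fiber at some point of $Y(K)$.

\begin{lem}\label{l:catalogue}
If $\tau$ has a catalogue then Theorem~\ref{t:irreducible} holds for $\tau$.
\end{lem}

\begin{proof}
Let $\tilde Y\to Y$ be the scheme of coordinate systems on the given formal Lie group. Zariski-locally on $Y$, it is the product of $Y$, $GL(d)$, and an infinite-dimensional affine space. So $\tilde Y$ is integral. By (a) and (b), the image of the natural morphism $\tilde Y\to\cF_d$ is contained in $Z_\tau$ and contains $S_\tau$.

Let $\eta_\tau$ be the image of the generic point of $\tilde Y$. Its type is $\ge\tau$. Its closure contains $S_\tau$, so its type is $\le\tau$ by \S\ref{sss:Yang}. Thus $\eta_\tau\in S_\tau$. Using \S\ref{sss:Yang} again, we see that the closure of $\eta_\tau$ is contained in $Z_\tau$.

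Conversely, let $x\in Z_\tau$. Apply Theorem~\ref{t:main} over an algebraic closure of the residue field of $x$, and lift the coordinates to the resulting deformation. We see that $x$ is a specialization of a point of $S_\tau$, so it lies in the closure of $\eta_\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:irreducible}}
By Lemma~\ref{l:catalogue}, it suffices to construct catalogues.

\subsubsection{The case $\tau=(\nu,\emptyset)$}\label{sss:RZ}
Let $L:=\prod_{(e,h)\in\nu}L_{e,h}$. Consider the reduced $k$-scheme underlying the Rapoport--Zink space of $p$-divisible groups equipped with a quasi-isogeny from $L$, see \cite{RZ}. Viehmann \cite{Vi} proved that the group of self-quasi-isogenies of $L$ permutes the irreducible components of this scheme transitively. The action changes only the quasi-isogeny. So any one irreducible component, equipped with the formal completion of the universal $p$-divisible group, is a catalogue. (This completion is a formal Lie group by \cite[Ch.~II]{Me}.)

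\subsubsection{The general case}
Let $\tau=(\nu,\lambda)$. By \S\ref{sss:RZ} and Lemma~\ref{l:catalogue}, $Z_{(\nu,\emptyset)}$ is the underlying set of an integral closed subscheme $\Spec A\subset\cF_{d''}$. Choosing a $V$-basis for the universal formal group over $A$, we get $c''\in\cM_{d''}(A)$.

The scheme $Y:=\cN\times\Spec A$ is the spectrum of a polynomial algebra over $A$, so it is integral. It carries the formal group with $\lambda$-triangular constants $(b,c'')$, where $b$ is the universal point of $\cN$. By Proposition~\ref{p:triangular}(i--ii), this is a catalogue for $\tau$. \qed

\subsection{Proof of Corollary~\ref{c:invariant}}
(i) By Theorem~\ref{t:irreducible}, each $Z_\tau$ is closed and irreducible. Conversely, let $Z$ be closed, irreducible, and isogeny-invariant, and let $\tau$ be the type of its generic point. Then $Z\subset Z_\tau$ by \S\ref{sss:Yang}. Since $Z\supset S_\tau$, we get $Z=Z_\tau$.

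(ii) If an isogeny-invariant subset is closed then its set of types is upward closed by Theorem~\ref{t:irreducible}. It remains to show that an upward closed set of types of dimension $d$ is generated by finitely many of its elements.

For $1\le e\le d$, let $h_e(\nu)\in\BN\cup\{\infty\}$ be the least integer $y$ with $Q_\nu(y)\ge e$. The functions $Q_\nu$ are concave and nondecreasing, and the vertices of their graphs are lattice points. So $Q_\nu\ge Q_{\nu_0}$ if and only if $h_e(\nu)\le h_e(\nu_0)$ for all $e$. Thus the numbers $h_1(\nu),\ldots,h_d(\nu),r_1(\lambda),\ldots,r_d(\lambda)$ embed the ordered set of types into $(\{0,1,\ldots\}\cup\{\infty\})^{2d}$. Now apply Dickson's lemma. \qed

\section{Unipotent algebraic groups}\label{s:unipotent}
In this section we prove the part of Theorem~\ref{t:affine} in which both fibers are unipotent.

\subsection{Recollections}
We use the following facts from \cite[Ch.~VII]{Se}. Let $U$ be a unipotent algebraic group over $K$ of dimension $d$. Then $U$ is an iterated extension of copies of $\BG_a$, and as a variety it is isomorphic to $\BA^d$. There is an isogeny $W_\mu\to U$ for a unique partition $\mu$, which we call the type of $U$. One has
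\begin{equation}\label{e:image of p^m}
\dim p^mU=d-r_m(\mu).
\end{equation}
The formal completion of $U$ has type $(\emptyset,\mu)$.

\subsection{Moving one box}
\begin{lem}\label{l:box}
Let $\kappa$ be a partition of $d-1$. Let $\mu$ and $\lambda$ be partitions obtained from $\kappa$ by adding a box to column $i$ and to column $j$, respectively, where $i<j$. Let $U$ be a unipotent algebraic group over $K$ of type $\mu$. Then there is a commutative group scheme $\cU$ over $K[t]$, isomorphic as a scheme to $\BA^d_{K[t]}$, whose fiber at $t=0$ is $U$ and whose geometric generic fiber is unipotent of type $\lambda$.
\end{lem}

\begin{proof}
The Verschiebung embeds $W_\kappa$ into both $W_\mu$ and $W_\lambda$, with quotient $\BG_a$. Choose an isogeny $W_\mu\to U$, and let $U'\subset U$ be the image of $W_\kappa$. Then $U'$ has type $\kappa$, and $U/U'\simeq\BG_a$. Pushing out $W_\lambda$ along the isogeny $W_\kappa\to U'$, we get another extension $U_1$ of $\BG_a$ by $U'$; it has type $\lambda$.

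Let $\tilde U$ be the quotient of $U\times U_1$ by the antidiagonal copy of $U'$. This is an extension of $\BG_a^2$ by $U'$. Define $\cU\subset\tilde U\otimes K[t]$ to be its pullback along the closed embedding
\[
\BG_a\to\BG_a^2,\qquad x\mapsto((1-t)x,\,tx).
\]
The fibers of $\cU$ at $t=0$ and $t=1$ are $U$ and $U_1$. As a scheme, $\cU$ is a $U'$-torsor over $\BA^1_{K[t]}$. Such a torsor is trivial, so $\cU\simeq\BA^d_{K[t]}$.

Let $\lambda^*$ be the type of the geometric generic fiber. Specializing to $t=1$, we get $r_m(\lambda^*)\le r_m(\lambda)$ for all $m$. Let us prove the opposite inequalities.

If $m<j$ then $r_m(\lambda)=r_m(\kappa)$, and $r_m(\kappa)\le r_m(\lambda^*)$ because the generic fiber contains $U'$.

If $m\ge j$ then $r_m(\mu)=r_m(\lambda)=r_m(\kappa)+1$. By \eqref{e:image of p^m}, the algebraic groups $p^mU$ and $p^mU_1$ have the same dimension as their subgroup $p^mU'$, so they are equal to it. Therefore $p^m\tilde U=p^mU'$. The generic fiber is a subgroup of the base change of $\tilde U$, so
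\[
d-r_m(\lambda^*)\le\dim p^mU'=d-r_m(\lambda).
\]
Thus $\lambda^*=\lambda$.
\end{proof}

\subsection{Moving several boxes}
\begin{prop}\label{p:unipotent}
Let $U$ be a unipotent algebraic group over $k$ of type $\mu$. Suppose that $|\lambda|=|\mu|$ and $r_m(\lambda)\le r_m(\mu)$ for all $m$. Then $U$ is the closed fiber of a smooth affine commutative group scheme over $k[[t]]$ whose geometric generic fiber is a unipotent algebraic group of type $\lambda$.
\end{prop}

\begin{proof}
Let $d:=|\mu|$. Let $\cP_D$ be the scheme of commutative group structures on $\BA^d$ with neutral element $0$ such that addition and inversion are given by polynomials of degree $\le D$. It has finite type over $k$, and it is closed in $\cP_{D+1}$. For large $D$, the group $U$ comes from a point $x\in\cP_D(k)$.

In Lemma~\ref{l:box}, one can choose coordinates on $\cU$ that vanish on the zero section and restrict at $t=0$ to any given coordinates on $U$ vanishing at $0$. To do this, compose an arbitrary isomorphism $\cU\simeq\BA^d_{K[t]}$ with a translation and an automorphism of $\BA^d_K$. So for partitions as in that lemma, every unipotent point of $\cP_D$ of type $\mu$ is a specialization of a unipotent point of type $\lambda$ in $\cP_{D'}$ for some $D'\ge D$.

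Our assumptions mean that $\lambda$ dominates $\mu$. So $\lambda$ is obtained from $\mu$ by finitely many moves as in Lemma~\ref{l:box}, see \cite[Ch.~I, \S 1]{Mac}. Therefore, for large $D$, the point $x$ is a specialization of a unipotent point $y\in\cP_D$ of type $\lambda$. Apply Lemma~\ref{l:arc} to the closure of $y$.
\end{proof}

\section{From $\BG_a$ to $\BG_m$}\label{s:dilatation}
In this section $R$ is a complete discrete valuation ring with residue field $k$ and uniformizer $\pi$. We put $R_n:=R/\pi^nR$. A \emph{model} is a smooth separated commutative group $R$-scheme of finite type. To \emph{enlarge} $R$ means to replace it by a finite extension and to base change all given objects; $\pi$ then denotes a uniformizer of the new ring.

\subsection{Recollections}
\subsubsection{Dilatations}\label{sss:dilatations}
Let $\cE$ be a model, and let $Z\subset\cE\otimes R_n$ be a closed subgroup which is smooth over $R_n$. The \emph{dilatation} of $\cE$ along $Z$ is obtained by adjoining to $\cO_\cE$ the fractions $f/\pi^n$, where $f$ runs through the ideal of $Z$ in $\cE$. It is a model, it is affine over $\cE$, and it has the same generic fiber. Its formation commutes with enlarging $R$ and with pullback along smooth homomorphisms. Its $\pi$-adic completion depends only on $Z$ and on the $\pi$-adic completion of $\cE$. See \cite{WW,MRR}.

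\subsubsection{Extensions by $\BG_m$}\label{sss:Barsotti}
Let $\cB$ be an abelian scheme over $R$. By the Barsotti--Weil formula, extensions of $\cB\otimes R_n$ by $\BG_m$ are classified by the $R_n$-points of the dual abelian scheme. The latter is smooth, so every such extension lifts to $R$.

\subsubsection{Witt vectors}\label{sss:Witt}
(i) Let $U$ be a unipotent algebraic group over $k$ with a subgroup $\BG_a$. For large $r$, the embedding
\[
\BG_a\to W_{r+1},\qquad x\mapsto(0,\ldots,0,x)
\]
extends to a homomorphism $U\to W_{r+1}$. This is a consequence of exactness of the Dieudonn\'e functor, see \cite[Ch.~V, \S 1]{DG}.

(ii) Let $E(T)=1+T+\ldots$ be the Artin--Hasse exponential. For every $k$-algebra $A$, the formula $(x_0,x_1,\ldots)\mapsto\prod_iE(x_iT^{p^i})$ defines a homomorphism $W(A)\to A[[T]]^\times$.

\subsection{The inductive step}
\begin{prop}\label{p:step}
Let $0\to\BG_a\to G\to\bar G\to0$ be an exact sequence of algebraic groups over $k$, and let $B$ be the common maximal abelian quotient of $G$ and $\bar G$. Let $\bar\cG\to\cB$ be a homomorphism from a model to an abelian scheme whose closed fiber is $\bar G\to B$. After enlarging $R$, there exist an extension $\cS$ of $\cB$ by $\BG_m$ and a dilatation $\cG$ of $\bar\cG\times_\cB\cS$ such that the closed fiber of $\cG\to\bar\cG$ is $G\to\bar G$.
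\end{prop}

\begin{proof}
\emph{Step 1: a character.} The affine part $L\subset G$ is the product of a torus and a unipotent group. By \S\ref{sss:Witt}(i), there is a homomorphism $f=(f_0,\ldots,f_r):L\to W_{r+1}$ whose restriction to $\BG_a$ is $x\mapsto(0,\ldots,0,x)$. Put $n:=p^r$.

Enlarge $R$ by an extension of ramification index at least $n+1$. The old maximal ideal then maps to zero in $R_{n+1}$. So $R_{n+1}=k[\pi]/(\pi^{n+1})$, and the reduction of $\bar\cG\to\cB$ modulo $\pi^{n+1}$ is obtained from $\bar G\to B$ by extension of scalars from $k$. By \S\ref{sss:Witt}(ii), we have a homomorphism
\[
\chi:L\otimes_kR_{n+1}\to\BG_m,\qquad \chi:=\prod_{i=0}^rE(f_i\pi^{p^i}).
\]
Its restriction to $\BG_a$ is given by
\begin{equation}\label{e:chi}
\chi(x)=1+\pi^nx.
\end{equation}

\smallskip
\emph{Step 2: definition of $\cG$.} Push out the extension $0\to L\to G\to B\to0$ along $\chi$. By \S\ref{sss:Barsotti}, the result is the reduction of an extension $\cS$ of $\cB$ by $\BG_m$. Let $\cE:=\bar\cG\times_\cB\cS$; this is an extension of $\bar\cG$ by $\BG_m$. By construction, we have a homomorphism
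\[
\psi:G\otimes_kR_{n+1}\to\cE\otimes R_{n+1}
\]
over $\bar\cG\otimes R_{n+1}$ whose restriction to $\BG_a$ is \eqref{e:chi}. Modulo $\pi^n$ it kills $\BG_a$, so it defines a splitting $s:\bar\cG\otimes R_n\to\cE\otimes R_n$. Let $\cG$ be the dilatation of $\cE$ along the image of $s$.

Near any point of $\bar G$, lift $s$ to a local section $\tilde s$ of the $\BG_m$-torsor $\cE\to\bar\cG$. Over this neighborhood, $\cG$ is the scheme of pairs $(g,z)$ such that $g\in\bar\cG$, $z\in\BA^1$, and $1+\pi^nz$ is invertible. The map to $\cE$ is
\begin{equation}\label{e:local}
(g,z)\mapsto(1+\pi^nz)\cdot\tilde s(g).
\end{equation}

\smallskip
\emph{Step 3: the closed fiber.} For a $k$-algebra $A$, let $H(A)$ be the group of pairs $(g,w)$, where $g\in\bar G(A)$, the point $w\in\cE(A\otimes_kR_{n+1})$ lies over the constant point $g\in\bar\cG(A\otimes_kR_{n+1})$, and $w\equiv s(g)$ modulo $\pi^n$.

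Let $y\in\cG(A)$ lie over $g\in\bar G(A)$. Since $\cG\to\bar\cG$ is smooth, $y$ lifts to a point of $\cG(A\otimes_kR_{n+1})$ lying over the constant point $g$. Let $w$ be the image of this lift in $\cE$. Formula \eqref{e:local} shows that $w$ does not depend on the lift and that $y\mapsto(g,w)$ is a bijection $\cG(A)\to H(A)$. It is a homomorphism because a sum of lifts is a lift of the sum.

So the closed fiber of $\cG$ is $H$. It is an extension of $\bar G$ by $\BG_a$, where $x\in\BG_a$ corresponds to $(0,1+\pi^nx)$. The homomorphism $\psi$ defines a homomorphism $G\to H$. It induces the identity on $\bar G$, and by \eqref{e:chi} it induces the identity on $\BG_a$. So it is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{t:affine}}
The implication (ii)$\Rightarrow$(i) follows from \S\ref{sss:Yang} applied to the formal completion along the zero section.

Assume (i), and write $G_0=T\times U$, where $T$ is a torus and $U$ is unipotent of type $\mu$. We have $|\lambda|\le|\mu|$. Let $\bar\mu$ be the partition formed by the first $|\lambda|$ boxes of $\mu$, counted column by column. Then
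\[
r_m(\bar\mu)=\min(|\lambda|,r_m(\mu))\ge r_m(\lambda).
\]
The kernel of the truncation map $W_\mu\to W_{\bar\mu}$ is smooth and connected. Let $U'$ be its image under an isogeny $W_\mu\to U$. Then $U/U'$ has type $\bar\mu$.

By Proposition~\ref{p:unipotent}, $G_0/U'$ is the closed fiber of an affine model over $k[[t]]$ whose geometric generic fiber is isogenous to $T\times W_\lambda$. Choose a filtration of $U'$ with successive quotients $\BG_a$, and apply Proposition~\ref{p:step} with $B=0$ to each of its steps. Each time the model remains affine, and its generic fiber is multiplied by $\BG_m$. At the end, the closed fiber is $G_0$. It remains to note that a finite extension of $k[[t]]$ is $k$-isomorphic to $k[[t]]$. \qed

\subsection{Proof of Theorem~\ref{t:abelian}}
Let $R:=R_0$. After enlarging $R$, we can lift $B$ to an abelian scheme $\cB$ with a polarization $\phi:\cB\to\cB^\vee$. In equal characteristic, take the constant lift. In mixed characteristic, use the theorem of Mumford and Norman--Oort \cite{NO} that every polarized abelian variety over $k$ lifts to a finite extension of $W(k)$.

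\subsubsection{Construction of $\cG$}\label{sss:construction of G}
We prove a more precise statement: after enlarging $R$, there is a model $\cG$ which is obtained by finitely many dilatations from an extension $\cH$ of $\cB$ by a split torus, and such that the closed fiber of $\cG\to\cB$ is $G_0\to B$.

We use induction on the dimension of the unipotent part of $G_0$. If it is zero then $G_0$ is an extension of $B$ by a torus, and we use \S\ref{sss:Barsotti}. Otherwise, choose a subgroup $\BG_a\subset G_0$. Let $\bar\cG\to\bar\cH$ be given by the induction hypothesis for $G_0/\BG_a$, and let $\cS$ and $\cG$ be given by Proposition~\ref{p:step}. By \S\ref{sss:dilatations}, $\bar\cG\times_\cB\cS$ is obtained by dilatations from $\cH:=\bar\cH\times_\cB\cS$. So the same is true for $\cG$. This proves (i).

\subsubsection{Mumford's construction}\label{sss:Mumford}
Let $X$ be the character group of the toric part of $\cH$, and let $c:X\to\cB^\vee(R)$ be the homomorphism classifying $\cH$. Let $P$ be the Poincar\'e biextension on $\cB\times\cB^\vee$. Suppose that we are given

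(a) a homomorphism $c':X\to\cB(R)$ with $\phi\circ c'=c$;

(b) a symmetric trivialization $\theta$ of the biextension $(c'\times c)^*P^{-1}$ of $X\times X$ over $R[1/\pi]$ such that $\theta(x,x)$ has positive valuation for all $x\ne0$.

\noindent Then there is a semi-abelian scheme $\cA$ over $R$ whose generic fiber is an abelian variety and whose $\pi$-adic completion is isomorphic to that of $\cH$. See \cite[Ch.~III]{FC}.

The data (a) and (b) exist after enlarging $R$. Indeed, let $x_1,\ldots,x_l$ be a basis of $X$. Since $\phi$ is finite and flat, we can lift the points $c(x_i)$ to $\cB$ over a finite extension; this gives $c'$. A trivialization $\theta$ is freely determined by its values $\theta(x_i,x_j)$, which are nonzero elements of the generic fibers of certain invertible $R$-modules. For $i<j$, take a generator of this module. For $i=j$, take $\pi$ times a generator. For $i>j$, define $\theta(x_i,x_j)$ by symmetry. If $x=\sum n_ix_i$ then $\theta(x,x)$ has valuation $\sum n_i^2$.

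\subsubsection{Construction of $\cG'$}
Let $\cA$ be as in \S\ref{sss:Mumford}. The $\pi$-adic completions of $\cA$ and $\cH$ are isomorphic. By \S\ref{sss:dilatations}, we can therefore perform on $\cA$ the sequence of dilatations from \S\ref{sss:construction of G}. The resulting model $\cG'$ has the same $\pi$-adic completion as $\cG$, so its closed fiber is $G_0$. Its generic fiber is that of $\cA$. This proves (ii). \qed

\appendix
\section{Zariski dense arcs}\label{s:arcs}
\subsection{The statement}
The following standard fact was used in the proofs of Propositions~\ref{p:finite height} and~\ref{p:unipotent}.

\begin{lem}\label{l:arc}
Let $Y$ be an integral $k$-scheme of finite type, and let $x\in Y(k)$. Then there is a $k$-morphism $\Spec k[[t]]\to Y$ that takes the closed point to $x$ and the generic point to the generic point of $Y$.
\end{lem}

\begin{proof}
We can assume that $e:=\dim Y>0$. Let $Y'$ be the normalization of the blow-up of $Y$ at $x$. The fiber of $Y'$ over $x$ has codimension $1$, so it contains a smooth point $x'\in Y'(k)$. Let $z_1,\ldots,z_e$ be local parameters at $x'$.

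The field $k((t))$ has infinite transcendence degree over $k$. So we can choose algebraically independent elements $w_1,\ldots,w_e\in tk[[t]]$. Consider the local homomorphism
\[
\cO_{Y',x'}\hookrightarrow k[[z_1,\ldots,z_e]]\to k[[t]],\qquad z_i\mapsto w_i.
\]
Its image has transcendence degree $e$ over $k$. So its kernel is zero.
\end{proof}

\begin{thebibliography}{MRR}

\bibitem[dJO]{dJO} A.~J.~de Jong and F.~Oort, \emph{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. \textbf{13} (2000), 209--241.

\bibitem[DG]{DG} M.~Demazure and P.~Gabriel, \emph{Groupes alg\'ebriques, Tome I}, Masson and North-Holland, 1970.

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Ga]{Ga} D.~Gale, \emph{A theorem on flows in networks}, Pacific J. Math. \textbf{7} (1957), 1073--1082.

\bibitem[Ge]{Ge} M.~Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. \textbf{73} (1961), 324--348.

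\bibitem[Gr]{Gr} A.~Grothendieck, \emph{Groupes de Barsotti--Tate et cristaux de Dieudonn\'e}, Presses de l'Universit\'e de Montr\'eal, 1974 (see the letter to Barsotti in the appendix).

\bibitem[KP]{KP} H.~Kraft and C.~Procesi, \emph{Closures of conjugacy classes of matrices are normal}, Invent. Math. \textbf{53} (1979), 227--247.

\bibitem[La]{La} P.~S.~Landweber, \emph{Annihilator ideals and primitive elements in complex bordism}, Illinois J. Math. \textbf{17} (1973), 273--284.

\bibitem[LNV]{LNV} E.~Lau, M.-H.~Nicole, and A.~Vasiu, \emph{Stratifications of Newton polygon strata and Traverso's conjectures for $p$-divisible groups}, Ann. of Math. \textbf{178} (2013), 789--834.

\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Man]{Man} Yu.~I.~Manin, \emph{The theory of commutative formal groups over fields of finite characteristic}, Russian Math. Surveys \textbf{18} (1963), no.~6, 1--83.

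\bibitem[MRR]{MRR} A.~Mayeux, T.~Richarz, and M.~Romagny, \emph{N\'eron blowups and low-degree cohomological applications}, arXiv:2001.03597.

\bibitem[Me]{Me} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[MRT]{MRT} A.~M\'ezard, M.~Romagny, and D.~Tossici, \emph{Sekiguchi--Suwa theory revisited}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014), 163--200.

\bibitem[Mu]{Mu} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. \textbf{24} (1972), 239--272.

\bibitem[NO]{NO} P.~Norman and F.~Oort, \emph{Moduli of abelian varieties}, Ann. of Math. \textbf{112} (1980), 413--439.

\bibitem[O1]{O1} F.~Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. \textbf{152} (2000), 183--206.

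\bibitem[O2]{O2} F.~Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001, 417--440.

\bibitem[RZ]{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton University Press, 1996.

\bibitem[Ry]{Ry} H.~J.~Ryser, \emph{Combinatorial properties of matrices of zeros and ones}, Canad. J. Math. \textbf{9} (1957), 371--377.

\bibitem[Sek]{Sek} T.~Sekiguchi, \emph{On the deformations of Witt groups to tori, II}, J. Algebra \textbf{138} (1991), 273--297.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Groupes alg\'ebriques et corps de classes}, Hermann, 1959.

\bibitem[Ta]{Ta} J.~Tate, \emph{$p$-divisible groups}, in: Proceedings of a conference on local fields (Driebergen, 1966), Springer, 1967, 158--183.

\bibitem[Vi]{Vi} E.~Viehmann, \emph{Moduli spaces of $p$-divisible groups}, J. Algebraic Geom. \textbf{17} (2008), 341--374.

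\bibitem[WW]{WW} W.~C.~Waterhouse and B.~Weisfeiler, \emph{One-dimensional affine group schemes}, J. Algebra \textbf{66} (1980), 550--568.

\bibitem[Ya]{Ya} Y.~Yang, \emph{Cartier base change and specialization of smooth formal groups}, arXiv:2611.41437.

\bibitem[Zi]{Zi} Th.~Zink, \emph{Cartiertheorie kommutativer formaler Gruppen}, Teubner-Texte zur Mathematik 68, Teubner, 1984.

\end{thebibliography}

\end{document}
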